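\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\cE}{\mathcal E}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\const}{const}

\begin{document}

\title[Bulk universality for coupled random matrices]
{Giambelli compatibility and bulk universality for coupled random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove bulk universality for the Hermitian two-matrix model with general
potentials, and for the matrix model with a general potential and an arbitrary
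bounded external source. The limiting density is continuous. At every point
where it is positive, the averaged ratios of characteristic polynomials and the
correlation functions converge to those of the sine process. The main tool is
the determinantal identity satisfied by Giambelli compatible point processes.

We then show that every polynomial multi-matrix model is a mixture of external
source models. This gives fixed energy bulk universality for all such models
with tight operator norms, with no convexity or small coupling assumption.
\end{abstract}
\maketitle

\section*{Introduction}

This paper links two subjects: determinantal identities for ratios of
characteristic polynomials, and local eigenvalue statistics in models of several
interacting random matrices.

Let $x_1,\dots,x_N$ be random real points, and put
$$
D(z)=\prod_{j=1}^N(z-x_j),\qquad Z(u,v)=\av{\frac{D(v)}{D(u)}},
$$
where $\av{\,\cdot\,}$ denotes expectation. Fyodorov and Strahov \cite{FS},
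\cite{SF} found that the eigenvalues of a Hermitian one-matrix model satisfy
\begin{equation}\label{FS}
\av{\prod_{a=1}^d\frac{D(v_a)}{D(u_a)}}
=\det\left(\frac1{u_a-v_b}\right)^{-1}\det\left(\frac{Z(u_a,v_b)}{u_a-v_b}\right)
\end{equation}
for all $d$, all $u_a\in\C\setminus\R$ and all $v_a\in\C$. Borodin, Olshanski
and Strahov \cite{BOS} traced \eqref{FS} to the stability of Giambelli's formula
under averaging. Following them, we call a point process satisfying \eqref{FS}
\emph{Giambelli compatible}. Further examples are given in \cite{ASW} and
\cite{BL}.

In \cite{SF} and \cite{BOS} the function $Z$ is found from orthogonal
polynomials or from an explicit series. For coupled matrices no comparable
asymptotic information is available in general. As far as we know, the
conjecture that their bulk statistics are those of the sine process has been
proved only for special potentials or weak coupling. Our aim is to remove these
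restrictions. The starting observation is that \eqref{FS}, together with the
positivity of the measure, already controls $Z$ on the scale of the eigenvalue
spacing.

Below, $H$ is a random Hermitian $N\times N$ matrix with eigenvalues $\la_j$,
and $\mu_N=N^{-1}\sum\delta_{\la_j}$. Limits in $N$ may be taken along any
subsequence.

\subsection*{a) External sources and the two-matrix model}
Call $V\in C^2(\R)$ \emph{admissible} if $V''$ grows at most polynomially and
$V(x)/|x|\to+\infty$ as $|x|\to\infty$. The \emph{external source model} is
\begin{equation}\label{source}
\const\cdot\exp\bigl(-N\Tr(V(H)-AH)\bigr)\,dH,
\end{equation}
where $V$ is admissible and $A=A_N$ are deterministic Hermitian matrices with
$\sup_N\|A_N\|<\infty$. The \emph{matrix chain} of length $k\ge2$ is
\begin{equation}\label{chain}
\const\cdot\exp\Bigl(-N\Tr\Bigl(\sum_{j=1}^kV_j(H_j)-\sum_{j=1}^{k-1}H_jH_{j+1}\Bigr)\Bigr)
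\,dH_1\cdots dH_k .
\end{equation}
Here $V_1=V$ is admissible, the other $V_j$ are continuous, and
$V_j(x)/x^2\to+\infty$ for all $j$. In this model we set $H=H_1$ and $A=H_2$.
The case $k=2$ is the \emph{two-matrix model}.

In both models the measures $\av{\mu_N}$ are tight, so they converge along
subsequences. On the existence of the full limit see \cite{Gu}.

\begin{thmI}
In the model \eqref{source} or \eqref{chain}, suppose that $\av{\mu_N}\to\mu$
weakly, and let $m(z)=\int(z-x)^{-1}\mu(dx)$. Then $\mu$ has a continuous
density $\rho$. If $\rho(E)>0$ and $E_N\to E$, then the limits $m_\pm=m(E\pm i0)$
exist and the following hold.

{\rm(i)} Locally uniformly in $u_a\in\C\setminus\R$ and $v_a\in\C$,
$$
\av{\prod_{a=1}^d\frac{\det(E_N+v_a/N-H)}{\det(E_N+u_a/N-H)}}\longrightarrow
\det\left(\frac1{u_a-v_b}\right)^{-1}
\det\left(\frac{e^{m_a(v_b-u_a)}}{u_a-v_b}\right),
$$
where $m_a=m_\pm$ according to the sign of $\im u_a$.

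{\rm(ii)} For every $n$, the $n$th correlation function of the points
$N(\la_j-E_N)$ converges uniformly on compact sets to
$$
\det\left(\frac{\sin\pi\rho(E)(x_a-x_b)}{\pi(x_a-x_b)}\right)_{a,b=1}^n .
$$
\end{thmI}

For $A=0$, statement (ii) is the classical universality theorem, see \cite{PS},
\cite{DKMVZ}, \cite{LL}, and statement (i) goes back to \cite{SF}. Universality
for general sources and for chains was predicted by Zinn-Justin \cite{ZJ} and
Eynard \cite{Ey1}. With a source, it is known for quadratic $V$ \cite{Jo},
\cite{BK}, \cite{Sh}. Riemann--Hilbert methods also cover even polynomials $V$
when the source has two opposite eigenvalues \cite{BDK}. For the two-matrix model
the closest results are those of Duits, Kuijlaars and Mo \cite{DK}, \cite{DKM},
where $V_1$ is an even polynomial and $V_2$ is an even quartic.

\subsection*{b) General multi-matrix models}
Let $W$ be any self-adjoint noncommutative polynomial for which
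\begin{equation}\label{multi}
\const\cdot\exp\bigl(-N\Tr W(H_1,\dots,H_k)\bigr)\,dH_1\cdots dH_k
\end{equation}
is a probability measure, and let $H=H_1$.

\begin{thmII}
In the model \eqref{multi}, suppose that the norms $\|H_1\|,\dots,\|H_k\|$ are
tight, and that $\mu_N$ converges in law to a measure $\mu$, possibly random.
Then $\mu$ almost surely has a continuous density $\rho$. For every $E$ such
that $\rho(E)>0$ almost surely, the points $N(\la_j-E)$ converge in law to the
sine process of density $\rho(E)$.
\end{thmII}

If $\mu$ is random, the limit is understood as a mixture over $\rho(E)$. When
the norms are tight, $\mu_N$ always converges in law along subsequences. The
norms are tight, for example, if $W$ equals $\sum c_jH_j^{2n}$, with $c_j>0$,
plus arbitrary terms of lower degree (Lemma \ref{norms}); see \cite{GM} for
other confinement conditions. The closest earlier result is that of Figalli and
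Guionnet \cite{FG}, who proved universality for weakly coupled matrices. Their
work also treats spectral edges and real symmetric matrices, which we do not
consider.

\subsection*{c) The role of Giambelli compatibility}
The models of Theorem I are Giambelli compatible (\S1). In \S2 we show that the
case $d=2$ of \eqref{FS} excludes zeros of $Z(u,\cdot)$ from a half-plane and
gives an optimal variance bound. Compactness of the rescaled functions $Z$
follows. In \S3 the loop equation gives two differential equations for any limit
of $Z$. They have a four-dimensional space of solutions, and the local law and
the location of the zeros single out one solution. The hypotheses of this
argument are checked in \S4 and \S5. In \S6 we show that, conditionally on
suitable auxiliary matrices, \eqref{multi} becomes a model of the form
\eqref{source}.

Several ingredients have precedents. Normal families of entire functions were
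used for universality by Levin and Lubinsky \cite{LL}. Differential equations
for averaged ratios in the classical ensembles appear in \cite{DL}. Recent
characterizations of the sine processes by equilibrium equations and by loop
equations are given in \cite{As} and \cite{Loop}; we do not use them. The
identity behind \S4 is a form of the master loop equation of the physics
literature \cite{Ey2}. In \S6 we combine the reflection argument of chessboard
estimates \cite{FL} with the Hubbard--Stratonovich transformation, which is used
in a similar spirit for spin systems in \cite{BB}.

\section{Preliminaries on the models}

\subsection{Notation}
We write $\C_+$ for the open upper half-plane, $\tr=N^{-1}\Tr$, and $\Delta$ for
the Vandermonde determinant. The symbol $\|\cdot\|$ is the operator norm of a
matrix, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable. Constants $C$
do not depend on $N$. For a point process we put
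$$
G(z)=\frac{D'(z)}{D(z)}=\sum_j\frac1{z-x_j},\qquad F=F(u,v)=\frac{D(v)}{D(u)} .
$$
For fixed $N$ and nonreal $z,u$ these random variables are bounded. Identity
\eqref{FS} is preserved by real affine changes of variable.

\subsection{Polynomial ensembles}
A \emph{polynomial ensemble} is a probability density of the form
$\Delta(x)\det(f_l(x_j))_{j,l=1}^N$, where the functions $f_l$ have finite
moments. The next fact is known \cite{ASW}. We include a proof.

\begin{prop}\label{poly}
Polynomial ensembles are Giambelli compatible.
\end{prop}

\begin{proof}
By Andr\'eief's identity there are polynomials $P_1,\dots,P_N$ of degree $<N$
with $\int P_jf_l=\delta_{jl}$, and the density is
$\det(P_l(x_j))\det(f_l(x_j))/N!$. Form the determinant of the $N+d$ functions
$P_l(x)$, $(u_a-x)^{-1}$ at the $N+d$ points $x_j$, $v_b$. The error at $v$ of
the Lagrange interpolation of $(u-x)^{-1}$ at the $x_j$ is $F(u,v)/(u-v)$. Hence
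this determinant equals
$$
\det(P_l(x_j))\,\det\left(\frac1{u_a-v_b}\right)\prod_aF(u_a,v_a).
$$
Multiply by $\det(f_l(x_j))/N!$ and integrate over $x$. We get
$$
\det\bigl(K(u_a,v_b)\bigr)=\det\left(\frac1{u_a-v_b}\right)\av{\prod_aF(u_a,v_a)},
$$
where $K(u,v)=(u-v)^{-1}-\sum_lP_l(v)\int f_l(x)(u-x)^{-1}dx$. The case $d=1$
shows that $K=Z/(u-v)$.
\end{proof}

By the Harish-Chandra--Itzykson--Zuber formula, the eigenvalues of $H$ form a
polynomial ensemble in both models of Theorem I. For \eqref{source}, the $f_l$
span the same space as the functions $x^se^{N(ax-V(x))}$, where $a$ is an
eigenvalue of $A$ and $s\ge0$ is less than its multiplicity. For \eqref{chain},
Andr\'eief's identity gives, up to normalization,
$$
f_l(x_1)=\int x_k^{l-1}e^{-N(\sum V_j(x_j)-\sum x_jx_{j+1})}\,dx_2\cdots dx_k .
$$

\subsection{Norm bounds}

\begin{lem}\label{norms}
Consider \eqref{source}, or \eqref{chain}, or \eqref{multi} with $W$ equal to
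$\sum c_jH_j^{2n}$, $c_j>0$, plus terms of lower degree. Let $r$ be the largest
norm of the random matrices in the model. Then $\sup_N\av{e^{cr}}<\infty$ for
every $c$.
\end{lem}

\begin{proof}
Write the density as $\const\cdot e^{-NS}$. Suppose that one of the matrices has
an eigenvalue $t$ with $|t|=r\ge2$. Replace $t$ by $t'\in[-2,2]$, keeping the
eigenvectors and everything else. This perturbation has trace norm at most $2r$.
So it changes the trace of a monomial of degree $d$ by at most $2dr^d$, and in
\eqref{source} it changes $\Tr AH$ by at most $2r\|A\|$. In each case $S$
decreases by at least $\psi(r)$, where $\psi$ is independent of $N$ and
$\psi(r)/r\to\infty$.

The product $\prod(t-\la_j)^2$ over the other eigenvalues is at most
$(2r)^{2N}$, while $\int_{-2}^2\prod(t'-\la_j)^2dt'\ge e^{-2N}$ by Jensen's
inequality. So the conditional density of our eigenvalue at $t$ is at most
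$(2er)^{2N}e^{-N\psi(r)}$. Summing over the eigenvalues, we see that the density
of $r$ on $[2,\infty)$ is at most $CN(2er)^{2N}e^{-N\psi(r)}$.
\end{proof}

The proof of Theorem I uses only three properties of the pair $(H,A)$. Given
$A$, the law of $H$ is \eqref{source}. The eigenvalues of $H$ are Giambelli
compatible. All exponential moments of $\|H\|+\|A\|$ are bounded in $N$.

\section{A priori estimates for Giambelli compatible processes}

\begin{prop}\label{zero}
Consider a Giambelli compatible process and let $u\in\C_+$. The polynomial
$Z(u,\cdot)$ has no zeros in $\C_+$. Consequently,
\begin{equation}\label{HB}
|Z(u,\bar v)|\le|Z(u,v)|,\qquad v\in\C_+ .
\end{equation}
Moreover,
\begin{equation}\label{var}
\|G(u)-\av{G(u)}\|_2\le\frac1{2\im u}\,.
\end{equation}
\end{prop}

\begin{proof}
Let $v\in\C_+$ and $\chi=|u-v|^2/|u-\bar v|^2<1$. Identity \eqref{FS} with $d=2$
and the points $(u,\bar u)$, $(v,\bar v)$ reads
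$$
(1-\chi)\av{|F|^2}=|Z(u,v)|^2-\chi\,|Z(u,\bar v)|^2 .
$$
The left-hand side is positive, so $Z(u,v)\ne0$. Factoring $Z(u,\cdot)$ gives
\eqref{HB}. The same identity shows that
$\av{|F|^2}-|\av F|^2\le\chi\av{|F|^2}$. Divide by $|u-v|^2$ and let $v\to u$ to
obtain \eqref{var}.
\end{proof}

We will use the following inequality several times. If a polynomial $P$ has no
zeros in $\C_+$, and $\gamma=P'(u)/P(u)$ with $u\in\C_+$, then
\begin{equation}\label{elem}
\left|\frac{P(v)}{P(u)}\right|\le
\exp\left(\re\bigl((v-u)\gamma\bigr)+\frac{|v-u|^2\,|\im\gamma|}{2\im u}\right),
\qquad v\in\C .
\end{equation}
Indeed, apply $|1+t|\le e^{\re t+|t|^2/2}$ with $t=(v-u)/(u-\zeta)$ for each
zero $\zeta$, and note that $\sum_\zeta|u-\zeta|^{-2}\le|\im\gamma|/\im u$.

\begin{prop}\label{apriori}
Consider a sequence of Giambelli compatible processes such that $\av{G(z_0)}$ is
bounded for some $z_0\in\C_+$. Then, uniformly along the sequence:

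{\rm(i)} the averages \eqref{FS} are locally bounded on
$(\C\setminus\R)^d\times\C^d$, and hence $\|F(u,v)\|_p$ is locally bounded for
every $p<\infty$;

{\rm(ii)} $\av{e^{c|G(i)|}}$ is bounded for every $c$;

{\rm(iii)} $\|G(iY)-\av{G(iY)}\|_3\le CY^{-1/5}$ for $Y\ge1$.
\end{prop}

\begin{proof}
(i) Termwise comparison gives $|G(u)-G(z_0)|\le C|\im G(z_0)|$, locally
uniformly in nonreal $u$. Since $\im G(z_0)<0$, it follows that $\av{G(u)}$ is
locally bounded. We have $Z(u,u)=1$ and $Z_v(u,u)=\av{G(u)}$. So Proposition
\ref{zero} and \eqref{elem} bound $Z$ locally on $\C_+\times\C$, and complex
conjugation covers $\im u<0$. By \eqref{FS} and Cauchy's determinant formula,
the $d$-point average multiplied by $\Delta(u)\Delta(v)$ is locally bounded. The
average is holomorphic, so Cauchy's integral formula on small circles of
distinct radii removes this factor.

(ii) Put $\sigma=|\im G(i)|=\sum(1+x_j^2)^{-1}$. Then
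$$
|F(i,2i)|^2=\prod_j\Bigl(1+\frac3{1+x_j^2}\Bigr)\ge e^\sigma .
$$
Inequality \eqref{elem} for $P=D$ gives
$e^{\mp\re G(i)}\le e^{\sigma/2}|F(i\pm1,i)|$. Now apply (i).

(iii) We have $|G(iY)-G(i)|\le(Y-1)\sigma$, so $\|G(iY)\|_{12}\le CY$ by (ii).
Combine this with \eqref{var} and the inequality
$\|\cdot\|_3\le\|\cdot\|_2^{3/5}\|\cdot\|_{12}^{2/5}$.
\end{proof}

\section{A criterion for universality}

\subsection{The loop equation}
Suppose that, conditionally on some auxiliary data, the points have a rapidly
decaying density $\Delta(x)^2e^{-U(x)}$. Put
$$
\xi_j=\partial_jU,\qquad \Xi(z)=\sum_j\frac{\xi_j}{z-x_j}\,.
$$
We call the $\xi_j$ the \emph{forces}. The integral of
$\sum_j\partial_j\bigl((z-x_j)^{-1}F\Delta^2e^{-U}\bigr)$ vanishes. For nonreal
$z,u,v$ this gives
\begin{equation}\label{loop}
\av{\left(G(z)^2+\frac{G(z)-G(u)}{u-z}-\frac{G(z)-G(v)}{v-z}\right)F}
=\av{\Xi(z)F}.
\end{equation}

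\begin{thm}\label{crit}
Consider a sequence of Giambelli compatible processes, with integrable real
random variables $\xi_j$ satisfying \eqref{loop}. Assume the following.

{\rm(a)} There is a number $m_+$ with $\im m_+<0$ such that
$$
\lim_{Y\to\infty}\limsup_{N\to\infty}|\av{G(iY)}-m_+|=0 .
$$

{\rm(b)} There are real random variables $\beta=\beta_N$, bounded in $L^2$, such
that
$$
\Bigl\|\sum_j\frac{|\xi_j-\beta|}{1+x_j^2}\Bigr\|_2\to0 .
$$

Then $Z(u,v)\to e^{m_+(v-u)}$ locally uniformly on $\C_+\times\C$.
\end{thm}

\subsection{Proof of the criterion}
Write $m_+=\kappa-i\varrho$ and $m_-=\kappa+i\varrho$. By (a), Proposition
\ref{apriori} applies. So the functions $Z$ form a normal family, and it
suffices to identify the limit of a convergent subsequence.

\emph{Step 1: the force term.} Put $r=\sum(\xi_j-\beta)/(i-x_j)$ and write
$$
\Xi(z)=\beta G(z)+r+\varepsilon(z).
$$
By (b), $\|\varepsilon(z)\|_2\to0$ for each nonreal $z$. Let
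$B(u,v)=\av{\beta F}$ and $Q(u,v)=\av{rF}$, and keep $u,v$ in a compact subset
of $\C\setminus\R$. Take $z=\pm iY$ in \eqref{loop}, with $Y$ large, and put
$\delta=\|G(iY)-m_+\|_3$. H\"older's inequality and Proposition \ref{apriori}
give
$$
|m_\pm^2Z-m_\pm B-Q|\le C\bigl(\delta+\delta^2+Y^{-1}+\|\varepsilon(\pm iY)\|_2\bigr).
$$
The left-hand side does not depend on $Y$. The right-hand side tends to $0$ as
$N\to\infty$ and then $Y\to\infty$, by (a) and Proposition \ref{apriori}(iii).
Since $m_+\ne m_-$, we obtain
\begin{equation}\label{BQ}
B-2\kappa Z\to0,\qquad Q+(\kappa^2+\varrho^2)Z\to0 .
\end{equation}
These limits are locally uniform, so they may be differentiated.

\emph{Step 2: two differential equations.} We have $F_v=G(v)F$ and $F_u=-G(u)F$.
Letting $z\to v$ and $z\to u$ in \eqref{loop} therefore gives
$$
Z_{vv}+\frac{Z_u+Z_v}{u-v}=B_v+Q+o(1),\qquad
Z_{uu}-\frac{Z_u+Z_v}{u-v}=-B_u+Q+o(1).
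$$
Write the limit of $Z$ as $e^{\kappa(v-u)}S(u,v)$, and put $T=(S_u+S_v)/(u-v)$.
By \eqref{BQ},
\begin{equation}\label{PDE}
S_{vv}+\varrho^2S=-T,\qquad S_{uu}+\varrho^2S=T .
\end{equation}
In particular $T$ is holomorphic, and \eqref{PDE} holds on all of
$\C_+\times\C$. Subtracting the two equations, we get
$$
2T=(\partial_u-\partial_v)\bigl((u-v)T\bigr)=2T+(u-v)(T_u-T_v).
$$
Thus $T$ is a function of $u+v$. Applying $\partial_u+\partial_v$ to the first
equation now gives $T_{vv}+\varrho^2T=0$. The functions
$(u-v)e^{\pm i\varrho(u+v)}$ solve \eqref{PDE} with
$T=\pm2i\varrho\,e^{\pm i\varrho(u+v)}$. A solution with $T=0$ is a function of
$u-v$. Hence
$$
S=c_1e^{i\varrho(u-v)}+c_2e^{-i\varrho(u-v)}
+(u-v)\bigl(c_3e^{i\varrho(u+v)}+c_4e^{-i\varrho(u+v)}\bigr).
$$

\emph{Step 3: the constants.} From $S(u,u)=1$ we get $c_1+c_2=1$. By (a),
$$
S_v(iY,iY)=-i\varrho(c_1-c_2)-c_3e^{-2\varrho Y}-c_4e^{2\varrho Y}
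$$
tends to $-i\varrho$ as $Y\to\infty$. So $c_4=c_2=0$ and $c_1=1$.

The constant $c_3$ is invisible in these asymptotics, and we find it from
\eqref{HB}. Take $v=s+i$ there, divide by $s$, and let $s\to+\infty$. The result
is $|c_3|e^{\varrho}\le|c_3|e^{-\varrho}$. Hence $c_3=0$ and
$S=e^{i\varrho(u-v)}$. \qed

\section{The local law}

We return to the setting of Theorem I and verify condition (a).

\subsection{An approximate spectral curve}
Let $z=x+i\eta$, where $x$ lies in a fixed bounded interval $I$ and
$0<\eta\le1$. Put
$$
R=(z-H)^{-1},\quad g=\tr R,\quad m_N(z)=\av g,\quad y_N(z)=V'(x)-m_N(z)\in\C_+ .
$$
By \eqref{var},
\begin{equation}\label{varg}
\|g-m_N\|_2\le(2N\eta)^{-1}.
\end{equation}
In particular, $\mu_N\to\mu$ in probability.

Let $L$ be the maximum of $|V''|$ on the smallest closed interval containing $I$
and the spectrum of $H$. All moments of $L$ are bounded in $N$. On that interval
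the functions
$$
f_x(t)=\frac{V'(x)-V'(t)}{x-t},\qquad f_z(t)=\frac{V'(x)-V'(t)}{z-t}
$$
satisfy
\begin{equation}\label{fz}
|f_z|\le|f_x|\le L,\qquad|f_z'|\le\frac{2L}\eta,\qquad
|f_z-f_x|\le\frac{L\eta}{|z-t|}\,.
\end{equation}
For $\zeta\in\C_+$ define
$$
\cE_N(x,\zeta)=\zeta-V'(x)+\av{\tr f_x(H)(\zeta-A)^{-1}} .
$$

\begin{lem}\label{curve}
{\rm(i)} $|m_N(z)|\,|\im m_N(z)|\le\av L+(2N\eta^2)^{-1}$.

{\rm(ii)} For each compact $\mathcal K\subset\C_+$ there is a constant $C$ such
that, whenever $N\eta\ge1$ and $y_N(z)\in\mathcal K$,
$$
|\cE_N(x,y_N(z))|\le C\Bigl(\frac1{N\eta}+\sqrt\eta\Bigr).
$$
\end{lem}

\begin{proof}
For nonreal $\zeta$ put
$$
X=R(\zeta-A)^{-1},\qquad w(\zeta)=\tr X,\qquad p(\zeta)=\tr f_z(H)(\zeta-A)^{-1},
$$
$$
J(\zeta)=gw-\tr\bigl((V'(H)-A)X\bigr)=(g-V'(x)+\zeta)\,w-g+p .
$$
We have $\sum_{a,b}\partial X_{ab}/\partial H_{ab}=N^2gw$. So integration by
parts in $H$, with $A$ fixed, gives
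\begin{equation}\label{ibp}
\av{J\Phi}=-N^{-2}\av{\partial_X\Phi},\qquad
\partial_X=\sum_{a,b}X_{ab}\frac{\partial}{\partial H_{ab}}\,.
\end{equation}
Here $\Phi$ is any $C^1$ function which, together with its gradient, grows at
most polynomially. Write $y=y_N(z)$. With $\Phi=1$ and $\zeta=y$ we obtain
\begin{equation}\label{master}
m_N-\av{p(y)}=\av{(g-m_N)\,w(y)} .
\end{equation}
Now $|p(y)|\le L/\im y$, $|w(y)|\le1/(\eta\im y)$ and $\im y=|\im m_N|$. So (i)
follows from \eqref{varg}.

For (ii) we first show that $\|w(y)\|_2\le C$. Note that $\|g\|_2\le C$ by
\eqref{varg}, and that $\tr R^*R=|\im g|/\eta$. Take $\zeta=\bar y$ and
$\Phi=\bar J$ in \eqref{ibp}. Since $\partial_XR^*=R^*XR^*$, we have
$$
|\partial_X\bar g|+|\partial_X\bar w|\le C\eta^{-1}\tr R^*R\le C|g|\eta^{-2}.
$$
In an eigenbasis of $H$, the matrix $\partial_X\bar f_z(H)$ is obtained from $X$
by multiplying its entries by divided differences of $\bar f_z$. Estimating in
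the Hilbert--Schmidt norm and using \eqref{fz}, we get
$|\partial_X\bar p|\le CL\eta^{-2}$. Therefore
$$
\|J(\bar y)\|_2^2\le\frac C{(N\eta)^2}\av{|g|\,(1+|g|+|w(\bar y)|)+L}
\le C\bigl(1+\|w(\bar y)\|_2\bigr).
$$
On the other hand, $\im(g-V'(x)+\bar y)\le-\im y$, so the definition of $J$
gives $\|w(\bar y)\|_2\le C(1+\|J(\bar y)\|_2)$. These two inequalities imply
$\|w(\bar y)\|_2\le C$. Finally,
$$
\bigl|w(y)-\overline{w(\bar y)}\bigr|=\bigl|\tr(R-R^*)(y-A)^{-1}\bigr|
\le2|\im g|/\im y,
$$
and so $\|w(y)\|_2\le C$.

The right-hand side of \eqref{master} is thus $O(1/(N\eta))$. By \eqref{fz},
replacing $f_z$ by $f_x$ changes $p(y)$ by at most
$CL\eta(\tr R^*R)^{1/2}\le CL\sqrt{\eta|g|}$. After this replacement the
left-hand side of \eqref{master} is $-\cE_N(x,y)$.
\end{proof}

\subsection{The limiting density}
The functions $\cE_N$ are locally bounded and locally equicontinuous on
$\R\times\C_+$. This follows from the continuity and polynomial growth of $V''$
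and the moment bounds for $\|H\|$. It suffices to prove Theorem I along a
further subsequence of any given subsequence. So we assume from now on that
$\cE_N\to\cE$ locally uniformly. The function $\cE(x,\cdot)$ is holomorphic and
equals $\zeta-V'(x)+O(1/\im\zeta)$. Hence its zeros are isolated.

\begin{prop}\label{local}
The measure $\mu$ has a continuous density $\rho$. If $\rho(E)>0$, then $m(z)$
has a finite limit $m_+$ as $z\to E$ in $\C_+$, with $\im m_+=-\pi\rho(E)$, and
for $E_N\to E$
$$
\lim_{Y\to\infty}\limsup_{N\to\infty}|m_N(E_N+iY/N)-m_+|=0 .
$$
\end{prop}

\begin{proof}
Fix $E\in\R$, and suppose that $\im m(z)$ does not tend to $0$ as $z\to E$. By
Lemma \ref{curve}(i), $|m|\,|\im m|$ is bounded near $E$. So there are points
$z_n\to E$ such that $m(z_n)$ converges to a finite nonreal number $m_+$.

Let $\Gamma\subset\C_+$ be a circle centered at $V'(E)-m_+$ on which
$\cE(E,\cdot)$ does not vanish. Its radius can be taken arbitrarily small. For
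$x$ near $E$ and $N$ large, $|\cE_N(x,\cdot)|$ is bounded below on $\Gamma$ by a
positive constant. By Lemma \ref{curve}(ii) there are $\delta,Y_0>0$ such that,
for large $N$, the function $y_N$ takes no value on $\Gamma$ in the rectangle
$$
|x-E|\le\delta,\qquad Y_0/N\le\eta\le\delta .
$$
Fix a large $n$. For large $N$ the point $z_n$ lies in this rectangle and
$y_N(z_n)$ lies inside $\Gamma$. By connectedness, $y_N$ maps the whole
rectangle inside $\Gamma$. This proves the double limit. Letting $N\to\infty$ at
fixed $z$ also shows that $m(z)\to m_+$ as $z\to E$.

Thus $\im m$ has a finite limit at every real point, and so extends continuously
to $\R$. By Stieltjes inversion, $\mu$ has the continuous density
$-\pi^{-1}\im m(x+i0)$.
\end{proof}

\section{Proof of Theorem I}

Let $\rho(E)>0$, and consider the points $x_j=N(\la_j-E_N)$. For this process
$\av{G(u)}=m_N(E_N+u/N)$. So Proposition \ref{local} gives condition (a) of
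Theorem \ref{crit}, and Proposition \ref{apriori} applies.

\subsection{The forces}
Write $H=U\Lambda U^*$, with $U$ unitary and
$\Lambda=\operatorname{diag}(\la_j)$, and put $M=U^*AU$. Given $A$ and
$\Lambda$, the law of $U$ is Haar measure weighted by $e^{N\Tr\Lambda M}$. Denote
this conditional expectation by $\mathbb E$, and let $\alpha_j=\mathbb EM_{jj}$.
Integrating out $U$, we see that \eqref{loop} holds with
$$
\xi_j=V'(\la_j)-\alpha_j,\qquad|\alpha_j|\le\|A\| .
$$

\begin{lem}\label{mono}
The $\alpha_j$ are ordered in the same way as the $x_j$, and for every $j$
$$
\sum_{l\ne j}\frac{\alpha_j-\alpha_l}{x_j-x_l}\le\|A\|^2 .
$$
\end{lem}

\begin{proof}
Invariance of Haar measure gives
$\mathbb E\bigl([S,M]_{jl}+NM_{jl}\Tr\Lambda[S,M]\bigr)=0$ for anti-Hermitian
$S$, and hence for all $S$. Take $S$ to be the matrix unit with indices $(j,l)$.
We obtain
$$
\alpha_j-\alpha_l=N(\la_j-\la_l)\,\mathbb E|M_{jl}|^2
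=(x_j-x_l)\,\mathbb E|M_{jl}|^2 .
$$
It remains to note that $\sum_l|M_{jl}|^2\le\|A\|^2$.
\end{proof}

\subsection{Convergence of the ratios}
We check condition (b) with $\beta=V'(E_N)-\alpha_*$, where $\alpha_*$ is the
$\alpha_j$ of the point nearest to $0$. The potential contributes
$$
\sum_j\frac{|V'(\la_j)-V'(E_N)|}{1+x_j^2}\le\frac LN\sum_j\frac{|x_j|}{1+x_j^2}
\le L\sqrt{\frac{|G(i)|}N},
$$
which tends to $0$ in $L^2$. Next fix a large $\ell$, and let $\omega$ be the
oscillation of the $\alpha_j$ over the points in $[-\ell,\ell]$. Then
\begin{equation}\label{split}
\sum_j\frac{|\alpha_j-\alpha_*|}{1+x_j^2}
\le\omega\,|G(i)|+\frac{4\|A\|\,|G(i\ell)|}\ell\,.
\end{equation}
By (a) and Proposition \ref{apriori}(iii), the last term has $L^2$ norm at most
$C/\ell$ for large $N$, with $C$ independent of $\ell$.

Apply Lemma \ref{mono} to the leftmost point in $[-\ell,\ell]$, keeping the
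terms with $x_l>\ell$. Apply it also to the rightmost point, keeping the terms
with $x_l<-\ell$. Adding the results gives
$$
\omega\sum_{|x_l|>\ell}\frac1{|x_l|}\le4\|A\|^2 .
$$
The sum here equals $\int_{|t-E_N|>\ell/N}|t-E_N|^{-1}\mu_N(dt)$. It tends to
infinity in probability, because $\mu_N\to\mu$ in probability and
$\int|t-E|^{-1}\rho(t)\,dt=\infty$. Hence $\omega\to0$ in probability. Since
$\omega\le2\|A\|$, the moment bounds show that $\omega|G(i)|\to0$ in $L^2$.
Letting $N\to\infty$ and then $\ell\to\infty$ in \eqref{split} proves (b).

Theorem \ref{crit} now gives the limit of $Z$ for $\im u>0$, and complex
conjugation gives it for $\im u<0$. Together with \eqref{FS} and Proposition
\ref{apriori}(i), this proves part (i) of Theorem I.

\subsection{Convergence of the correlation measures}
Differentiate (i) in each $v_a$ at $v_a=u_a$. It follows that all joint moments
of the variables $G(u)-\re m_+$ converge, and that the limits depend only on
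$\rho(E)$.

Let $\nu=\sum(1+x_j^2)^{-1}\delta_{x_j}$. For nonreal $u\ne\pm i$, the integral
$\int(u-x)^{-1}\nu(dx)$ is a linear combination of $G(u)$ and $G(\pm i)$ whose
coefficients sum to zero. The functions $(u-x)^{-1}$ span a dense subspace of
$C_0(\R)$, and the total mass of $\nu$ has bounded moments. So the measures
$\av{\nu^{\otimes n}}$ converge vaguely, to limits which depend only on
$\rho(E)$. The same is then true of the correlation measures.

This conclusion applies in particular to the Gaussian model $V=cx^2$, $A=0$,
$E=0$, in which $\rho(0)$ can take any positive value. There the limit is the
sine process \cite{Me}. Therefore it is the sine process in every case.

\subsection{Convergence of the correlation functions}
By the Arzel\`a--Ascoli theorem, it remains to bound the $n$th correlation
function and its Lipschitz constant on $[-\ell,\ell]^n$. Fix $A$, $U$ and
$x_{n+1},\dots,x_N$. Put $P(x)=\prod_{j>n}(x-x_j)$ and $\gamma=|P'(i)/P(i)|$. As
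a function of $x_1,\dots,x_n$, the joint density is proportional to
$$
q=\Delta(x_1,\dots,x_n)^2\prod_{j\le n}\frac{P(x_j)^2}{|P(i)|^2}\,
e^{N(V(E_N)-V(E_N+x_j/N))+M_{jj}x_j}.
$$
By \eqref{elem}, $|P(x)/P(i)|\le e^{C\gamma}$ for complex $|x|\le\ell+1$. In the
other direction, for every real $t$,
$$
\int_{-\ell}^\ell\left(\log\Bigl|1+\frac{x-i}{i-t}\Bigr|-\re\frac{x-i}{i-t}\right)dx
\ge-\frac C{1+t^2}\,.
$$
Summing over the zeros $t$ of $P$ gives
$\int_{-\ell}^\ell\log|P(x)/P(i)|\,dx\ge-C\gamma$. Cauchy's estimate for $P'$
and Jensen's inequality now yield
$$
\sup_{[-\ell,\ell]^n}\bigl(q+|\nabla q|\bigr)
\le e^{C(1+\|A\|+\gamma)}\int_{[-\ell,\ell]^n}q .
$$
Integrate over the remaining variables and multiply by $N!/(N-n)!$. We have
$\gamma\le|G(i)|+n$, and there are at most $C|G(i)|$ points in $[-\ell,\ell]$.
So the correlation function and its Lipschitz constant are at most
$$
C\av{|G(i)|^ne^{C(\|A\|+|G(i)|)}} .
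$$
This is bounded by Lemma \ref{norms} and Proposition \ref{apriori}(ii). Theorem
I is proved. \qed

\section{Multi-matrix models as mixtures of Giambelli compatible processes}

\subsection{Sums of squares}
A \emph{word} of degree $d\ge1$ is a product $C_0HC_1H\cdots HC_d$ with
$N\times N$ matrix coefficients $C_j$. Under a trace we may assume $C_0=1$. We
write $|X|^2=\Tr XX^*$.

\begin{lem}\label{sos}
Let $d\ge2$ and $\|C_j\|\le K$. Then, for all Hermitian $H$,
$$
\re\Tr(HC_1\cdots HC_d)
=\frac{K^d}2\Tr\bigl(H^{2\lceil d/2\rceil}+H^{2\lfloor d/2\rfloor}\bigr)
-\sum_s|X_s(H)|^2 .
$$
Here each $X_s$ is a sum of two words of degree at most $\lceil d/2\rceil$. The
number of terms is bounded in terms of $d$, and the norms of their coefficients
are bounded in terms of $d$ and $K$.
\end{lem}

\begin{proof}
By the singular value decomposition, each $C_j/K$ is the mean of two unitary
matrices. So we may assume that $K=1$ and that the coefficients are unitary.
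Split the word as $PQ$, where $P$ and $Q$ begin with $H$ and have degrees
$\lceil d/2\rceil$ and $\lfloor d/2\rfloor$. Then
\begin{equation}\label{CS}
\re\Tr PQ=\tfrac12\Tr PP^*+\tfrac12\Tr QQ^*-\tfrac12|P-Q^*|^2 .
\end{equation}
The words $PP^*$ and $QQ^*$ have even degree, so it suffices to treat $d=2n$.

Consider the finite set of strings $\tau=(u_1,\dots,u_{2n})$ in the letters
$1,C_j,C_j^*$, taken up to cyclic rotation. Put
$$
\delta(\tau)=\Tr H^{2n}-\re\Tr(Hu_1\cdots Hu_{2n}).
$$
For each $\tau$, fix a rotation which begins with a longest cyclic run of
letters $1$. Let $h\ge0$ be the length of that run. By \eqref{CS},
\begin{equation}\label{walk}
\delta(\tau)=\tfrac12\delta(\tau')+\tfrac12\delta(\tau'')+\tfrac12|P_\tau-Q_\tau^*|^2,
\end{equation}
where $\tau'=(u_1,\dots,u_{n-1},1,u_{n-1}^*,\dots,u_1^*,1)$, and $\tau''$ is
built in the same way from the second half of $\tau$.

If $h\ge n-1$, then $\tau'=(1,\dots,1)$. Otherwise $\tau'$ contains a cyclic run
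of $2h+1$ letters $1$. Consider the random walk which moves from $\tau$ to
$\tau'$ or $\tau''$ with equal probabilities. From any string it reaches
$(1,\dots,1)$ within $n$ steps with probability at least $2^{-n}$. At that
string $\delta$ vanishes. Iterating \eqref{walk} gives
$$
\delta(\tau)=\tfrac12\sum_\sigma c_\sigma|P_\sigma-Q_\sigma^*|^2,
$$
where $c_\sigma$ is the expected number of visits to $\sigma$ before absorption.
Since $\sum c_\sigma\le n2^n$, the lemma follows.
\end{proof}

\subsection{Reduction to an external source}

\begin{prop}\label{mix}
In the model \eqref{multi}, suppose that the norms are tight. On a larger
probability space there are a random admissible polynomial $V_N$ and a random
Hermitian matrix $A_N$ with the following properties. Given $(V_N,A_N)$, the law
of $H$ is \eqref{source}. The norms $\|A_N\|$ are tight. The polynomials $V_N$
are tight in a countable discrete set which does not depend on $N$.
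\end{prop}

\begin{proof}
Suppose that, conditionally on some auxiliary matrices, the density of $H$ is
proportional to
\begin{equation}\label{stage}
\exp\bigl(-N\Tr V(H)-N\re\Tr\Omega(H)\bigr).
\end{equation}
Suppose that $V$ is an even polynomial whose coefficients lie in
$\{0,\frac12,1,\frac32,\dots\}$, and that $V$ is tight in the discrete set of
such polynomials. Suppose also that $\Omega$ is a sum of a bounded number of
words of degree at most $d$, whose coefficients have tight norms. Conditioning
on $H_2,\dots,H_k$ puts us in this situation with $V=0$.

Let $d\ge2$. Bring each word to the form $HC_1\cdots HC_l$, and let $K$ be the
least positive integer bounding the norms of all the coefficients. Apply Lemma
\ref{sos} to each word of degree at least $2$, making the choices in its proof
measurably. Then \eqref{stage} takes the form
$$
\exp\Bigl(-N\Tr\widetilde V(H)-N\re\Tr\Omega_1(H)+N\sum_s|X_s(H)|^2\Bigr).
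$$
Here $\Omega_1$ consists of the words of degree $1$, and $\widetilde V$ has the
same properties as $V$.

Introduce new auxiliary matrices $Y_s=X_s(H)+\Gamma_s$. The $\Gamma_s$ are
complex Gaussian matrices with density proportional to $e^{-N|\Gamma|^2}$,
independent of each other and of everything else. Their norms are tight, and so
are the norms of the $Y_s$. Conditioning on the $Y_s$ multiplies the density of
$H$ by $\prod_se^{-N|Y_s-X_s(H)|^2}$. The terms $|X_s(H)|^2$ cancel. We obtain
\eqref{stage} again, with $\widetilde V$ in place of $V$ and
$$
\Omega_1(H)-2\sum_sY_s^*X_s(H)
$$
in place of $\Omega$. The degree has dropped from $d$ to $\lceil d/2\rceil$.

After finitely many steps $d=1$, and then $-\re\Tr\Omega(H)=\Tr A_NH$ for a
Hermitian matrix $A_N$ with tight norm. The original density is integrable, so
at least one word of degree $\ge2$ was present. Hence the final polynomial $V_N$
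is nonconstant, and therefore admissible.
\end{proof}

\subsection{Proof of Theorem II}
Let $\bar\mu_N$ be the conditional expectation of $\mu_N$ given $(V_N,A_N)$. The
conditional process is Giambelli compatible. By \eqref{var}, the Stieltjes
transforms of $\mu_N$ and $\bar\mu_N$ at any fixed nonreal point differ by
$O(1/N)$ in $L^2$. Hence $\bar\mu_N\to\mu$ in law.

Every subsequence has a further subsequence along which the triple
$(V_N,\|A_N\|,\bar\mu_N)$ converges in law. By Skorokhod's theorem we may realize
the pairs $(V_N,A_N)$ on one probability space so that this triple converges
almost surely. Then, almost surely, $V_N$ is eventually constant, $\|A_N\|$ is
bounded, and $\bar\mu_N\to\mu$.

Theorem I applies to each such realization. It shows that $\mu$ has a continuous
density $\rho$. If $\rho(E)>0$, it also shows that the conditional correlation
functions of the points $N(\la_j-E)$ converge to those of the sine process of
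density $\rho(E)$. The sine process is determined by its correlation functions,
so the conditional laws converge. Averaging over the realizations completes the
proof. \qed

\end{document}
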